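\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\cC{\mathcal{C}}
\def\cF{\mathcal{F}}
\def\e{\varepsilon}
\def\ee{\mathrm{e}}
\def\dd{\mathrm{d}}
\def\bF{\overline{F}}
\def\vol{\operatorname{vol}}
\def\cp{\operatorname{cap}}

\title{Compactness of the ballistic aggregation model in every dimension, with heavy-tailed radii}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In ballistic aggregation, particles travel along random straight lines and attach to a growing cluster where they first touch it. The cluster has long been conjectured to have full dimension $d$, and this was known on $\Z^2$. We prove it for every $d\ge2$, both on $\Z^d$ and in $\R^d$: a cluster of $n$ equal particles has radius $O(n^{1/d})$. In $\R^d$ we allow i.i.d.\ radii. The dimension is $d$ whatever their law, and the density stays positive under an integral condition slightly stronger than a finite mean volume. This condition is also necessary when the law of the directions has an atom. Finally, we show that diffusion limited aggregation becomes compact if each walker has an arbitrarily small drift in a random direction.
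\end{abstract}

\section{Introduction}

Aggregation models describe a cluster which collects particles one at a time. They have been studied for sixty years in connection with colloids, aerosols and cosmic dust, and they share three features:
\begin{enumerate}
\item[(i)] transport: each particle arrives from far away along a random trajectory;
\item[(ii)] irreversibility: it stays forever where it first touches the cluster;
\item[(iii)] screening: the outer parts of the cluster intercept particles headed for the inner ones, so that the growth is neither local nor monotone.
\end{enumerate}
Random walk trajectories give Diffusion Limited Aggregation (DLA), whose clusters are believed to be fractal. Straight trajectories give \emph{ballistic aggregation}, introduced in three dimensions by Vold \cite{Vold} and Sutherland \cite{Suth}. The first simulations of this model also produced fractional exponents, but further simulations \cite{Meakin} and a heuristic argument of Ball and Witten \cite{BallWitten} supported the following prediction.

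\begin{conjecture}\label{conj}
In every dimension $d\ge2$, the ballistic aggregate of $n$ equal particles has radius $n^{1/d+o(1)}$.
\end{conjecture}

Bosch and Winter \cite{BW} adapted Kesten's method for DLA \cite{K87} to ballistic aggregation on $\Z^d$. They obtained the upper bound $O(n^{1/2})$, which proves the conjecture on $\Z^2$. To our knowledge this is the best rigorous result so far, so that the problem has remained open for all $d\ge3$ and for the original model in $\R^d$. For particles of unequal sizes even the expected answer is less clear, since simulations report a dimension which decreases as the sizes become more spread out \cite{EP}.

For the related model of ballistic \emph{deposition}, where blocks fall vertically on $\Z$, Comets, Dalmau and Saglietti \cite{CDS} developed a way to handle heavy-tailed sizes, building on work of Hambly and Martin \cite{HM}. They write the height as a last passage time over paths traced backwards in time. They then slice the weights into Bernoulli layers and bound the number of points that a path can collect in each layer.

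In this paper we bring that idea to aggregation. We prove Conjecture~\ref{conj} in all dimensions, on and off the lattice, in the strong form that the radius is of order exactly $n^{1/d}$. In $\R^d$ we show that no law of the radii can change the dimension, and that the density stays positive under the integral condition which Baslingker, Spivak and Vir\'ag \cite{BSV} recently found for greedy lattice animals. We also treat a model which interpolates between DLA and ballistic aggregation, and show that every positive drift gives a compact cluster. This was observed numerically for a similar planar model in \cite{FABM}.

Two obstacles separate our setting from that of \cite{CDS}. The first is that the positions of the particles are strongly dependent. We use only one fact about them: a cluster of large volume casts a large shadow, so the next particle is unlikely to land in any given ball. Measuring the cluster by its volume rather than its radius is what gives the exponent $1/d$; a similar device is used for DLA in \cite{K90,BY}. The second is that there is no cone of propagation to confine the paths. Instead, the length of a path is at most twice its own weight. Since a path of length $L$ collects a weight of order at most $L^{1-1/d}$, the estimate closes. On the lattice there is a single layer, and this step reduces to Kesten's count of paths. To reach the integral condition we must also use that all layers draw on a common budget of length. We take this idea from \cite{GGN,BSV}, where the weights are independent, and implement it by a counting argument which needs no independence.

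The paper is arranged as follows. Section~\ref{sec:models} defines the models and Section~\ref{sec:results} states the results. Section~\ref{sec:lpp} introduces the last passage problem. In Section~\ref{sec:outline} we deduce the theorems from three propositions, which are proved in Sections~\ref{sec:layers} to~\ref{sec:depo}. Section~\ref{sec:app} contains the proofs of three technical lemmas.

\section{Description of the models}\label{sec:models}

Fix $d\ge2$. We write $B(z,\rho)$ for the closed Euclidean ball and $\omega_d$ for the volume of the unit ball of $\R^d$. Fix also a probability measure $\nu$ on the unit sphere, the \emph{law of the directions}, whose support spans $\R^d$. The classical choice is the uniform measure $\sigma$.

A directed line is a pair $(u,y)$ with $|u|=1$ and $y\in u^\perp$, which stands for $t\mapsto y+tu$. We give lines the measure $\nu(\dd u)\,\dd y$. The lines meeting a compact set $E$ then have measure
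\[
\mu(E):=\int\pi_u(E)\,\nu(\dd u),
\]
where $\pi_u(E)$ is the $(d-1)$-dimensional volume of the projection of $E$ on $u^\perp$. A \emph{random line through $E$} is sampled from $\nu(\dd u)\,\dd y$, restricted to these lines and normalized.

\subsection{The continuum model}

Let $r_1,r_2,\dots$ be positive numbers. Set $X_1:=0$ and
\[
K_n:=\bigcup_{i\le n}B(X_i,r_i).
\]
Given $K_{n-1}$, we sample a random line through $K_{n-1}+B(0,r_n)$ and let $X_n$ be its first point in this set. Thus the $n$-th ball moves along the line until it touches the cluster, and the balls have disjoint interiors. Define
\[
R_n:=\max_{x\in K_n}|x|,\qquad S_n:=\Big(\sum_{i\le n}r_i^d\Big)^{1/d},\qquad \varphi_n:=\Big(\frac{S_n}{R_n}\Big)^d,
\]
with $S_0:=0$. The \emph{density} $\varphi_n$ is the fraction of $B(0,R_n)$ filled by the cluster. In particular $S_n\le R_n$.

When the radii are i.i.d., we sample them first and then run this construction. Their law on $(0,\infty)$ is denoted by $F$, and $\bF(s):=\P(r_1>s)$. Some of our results involve the following hypothesis.

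\medskip
\noindent\textbf{Assumption (F).} $\displaystyle\int_0^\infty\bF(s)^{\frac2{d+1}}s^{\frac{d-1}{d+1}}\,\dd s<\infty$.
\medskip

\noindent By monotonicity of $\bF$, it is equivalent to
\begin{equation}\label{eq:J}
J:=\sum_{j\in\Z}\big(2^{jd}\bF(2^j)\big)^{\frac2{d+1}}<\infty.
\end{equation}
It implies $\E r_1^d<\infty$. By H\"older's inequality, it holds if $\E[r_1^d(\log^+r_1)^\beta]<\infty$ for some $\beta>(d-1)/2$.

\subsection{The lattice models}

For a finite set $A\subset\Z^d$, let $\partial A$ be the set of sites outside $A$ with a nearest neighbor in $A$. Both lattice models start from $A_1:=\{0\}$ and set $A_n:=A_{n-1}\cup\{X_n\}$ for a random site $X_n\in\partial A_{n-1}$.

In the \emph{ballistic model} we identify each site with the closed unit cube around it. We sample a random line through the cubes of $\partial A_{n-1}$, and $X_n$ is the first of them that it meets. For $\nu=\sigma$ this is the model of \cite{BW}.

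In \emph{DLA with drift} $b\in(0,1)$, each particle picks a direction $u$ with law $\sigma$ and follows the $u$-\emph{walk}. This walk takes each unit lattice step $v$ with probability $(1+b\,u\cdot v)/(2d)$. It is transient, and its time reversal is the $(-u)$-walk. For a finite set $D$ and $x\in D$, let $q_u(x)$ be the probability that the $(-u)$-walk from $x$ never returns to $D$, and put $\cp_u(D):=\sum_{x\in D}q_u(x)$. The harmonic measure from infinity for the $u$-walk is $q_u/\cp_u(D)$. Given $u$, we sample $X_n$ from this measure with $D=A_{n-1}\cup\partial A_{n-1}$.

\section{Main Results}\label{sec:results}

Our first result says that the continuum aggregate is compact. For constant radii it gives Conjecture~\ref{conj} for the model of Vold and Sutherland.

\begin{theorem}\label{th:compact}
Suppose that the radii are i.i.d.\ and satisfy Assumption (F). There are constants $c,C>0$, depending on $d$, $\nu$ and $F$, such that almost surely, for all large $n$,
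\[
cn^{1/d}\le R_n\le Cn^{1/d}\qquad\text{and}\qquad\varphi_n\ge c.
\]
\end{theorem}

At this level of generality the assumption cannot be weakened.

\begin{theorem}\label{th:sharp}
Suppose that $\nu$ has an atom, and that the radii are i.i.d.\ and do not satisfy Assumption (F). Then $\limsup_nR_n/n^{1/d}=\infty$ almost surely.
\end{theorem}

For example, let the particles move parallel to the axes and let $\bF(s)\sim s^{-d}(\log s)^{-\beta}$ with $1<\beta\le(d+1)/2$. Then the particles have finite mean volume, and yet $\liminf_n\varphi_n=0$. The next result shows that the density can never decay faster than a power of $\log n$.

\begin{theorem}\label{th:any}
There is a constant $C=C(d,\nu)$ such that, for every deterministic sequence of radii, every $n\ge2$ and every $t\ge C(\log n)^{d-1}$,
\[
\P(R_n>tS_n)\le2\ee^{-t/4}.
\]
Consequently, for i.i.d.\ radii with an arbitrary law,
\[
\lim_{n\to\infty}\frac{\log\vol(K_n)}{\log R_n}=d\qquad\text{almost surely.}
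\]
\end{theorem}

For very heavy tails the density is again positive, and the cluster is described by its largest particles, as in \cite{CDS}.

\begin{theorem}\label{th:heavy}
Suppose that the radii are i.i.d.\ and that $\bF$ is regularly varying with index $-\alpha$, where $0<\alpha<d$. Choose $a_n$ with $n\bF(a_n)\to1$. Then $R_n/a_n$ and $1/\varphi_n$ are tight. Moreover, let $K_n^\e$ be the union of $\{0\}$ and the balls of $K_n$ with radius greater than $\e a_n$. Then, for each $\eta>0$,
\[
\lim_{\e\to0}\limsup_{n\to\infty}\P\big(d_{\mathrm H}(K_n,K_n^\e)>\eta a_n\big)=0,
\]
where $d_{\mathrm H}$ is the Hausdorff distance.
\end{theorem}

Our last theorem settles Conjecture~\ref{conj} on the lattice.

\begin{theorem}\label{th:lattice}
There is a constant $C=C(d,\nu)$ such that the ballistic model satisfies
\[
\P\Big(\max_{x\in A_n}|x|\ge t\Big)\le\ee^{-t}\qquad\text{for all }t\ge Cn^{1/d}.
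\]
The same holds for DLA with drift $b$ for all $t\ge Cn^{1/d}/b$, with $C=C(d)$. In both models, the radius of $A_n$ is almost surely of order $n^{1/d}$.
\end{theorem}

\begin{remark}
For equal particles there is no fractal regime at intermediate scales either. Suppose that all centers lie in $B(0,Cn^{1/d})$. Call a center $x$ sparse if, for some $\rho_x\le n^{1/d}$, the ball $B(x,\rho_x)$ contains fewer than $\e\rho_x^d$ centers. By Vitali's lemma, the sparse centers are covered by a family of such balls for which the $B(x,\rho_x/3)$ are disjoint. Comparing volumes shows that there are at most $3^d(C+1)^d\e n$ sparse centers.
\end{remark}

\begin{remark}
For every $\nu$, the bound $R_n=O(n^{1/d})$ requires $\E r_1^d<\infty$, because $R_n\ge S_n$. For $\nu=\sigma$ we do not know whether the density stays positive in the narrow window where $\E r_1^d<\infty$ but (F) fails. We also do not prove that $R_n/n^{1/d}$ converges.
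\end{remark}

\section{Last passage percolation representation}\label{sec:lpp}

In the continuum model, each particle $i\ge2$ touches an earlier one. Its \emph{parent} is the smallest $j<i$ with $|X_i-X_j|=r_i+r_j$. Following parents backwards in time leads to the first particle. An \emph{ancestral line} is a sequence $\gamma=(i_0,\dots,i_k)$ in which $i_0=1$ and each term is the parent of the next. Let $\cC_n$ be the set of ancestral lines with $i_k\le n$, and define
\[
w(\gamma):=\sum_{i\in\gamma}r_i,\qquad H_n:=\max_{\gamma\in\cC_n}w(\gamma).
\]
Thus $H_n$ is a last passage time whose weights are the radii. Since consecutive balls touch, we have
\begin{equation}\label{eq:length}
\sum_{l=1}^k|X_{i_l}-X_{i_{l-1}}|\le2w(\gamma)\qquad\text{and}\qquad R_n\le2H_n.
\end{equation}
Write $r_n^*:=\max_{i\le n}r_i$. By stopping a line as soon as its weight exceeds $L$, we also get
\begin{equation}\label{eq:stop}
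H_n>L\ge r_n^*\quad\Longrightarrow\quad L<w(\gamma)\le2L\ \text{ for some }\gamma\in\cC_n.
\end{equation}
To show that $H_n\le L$, it is therefore enough to examine polygonal paths of length at most $4L$ which visit centers in their order of arrival.

\section{General outline of the proofs}\label{sec:outline}

From now on $C$ denotes a constant which may change from line to line. It depends only on $d$ and $\nu$, and also on $F$ when the radii are random. We write $\cF_i$ for the $\sigma$-field generated by the first $i$ particles. All our upper bounds rest on the following two lemmas, proved in Section~\ref{sec:app}.

\begin{lemma}\label{lem:shadow}
There is $c_*=c_*(d,\nu)$ such that, if $E$ is compact and $\vol(E)\ge\omega_ds^d>0$, then a random line through $E$ meets any given ball of radius $\rho$ with probability at most $c_*(\rho/s)^{d-1}$.
\end{lemma}

\begin{lemma}\label{lem:cap}
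For every $b\in(0,1)$ and every finite nonempty $D\subset\Z^d$,
\[
\int\frac{\sigma(\dd u)}{\cp_u(D)}\le\frac{C(d)}{b\,|D|^{1-1/d}}.
\]
\end{lemma}

The lattice models need nothing else.

\begin{proof}[Proof of Theorem~\ref{th:lattice}]
Almost every line passes from one cube to the next through a facet. Hence a random line through the cubes of $\partial A_{i-1}$ is also a random line through those of $A_{i-1}\cup\partial A_{i-1}$, a set with at least $i$ sites. By Lemma~\ref{lem:shadow} or Lemma~\ref{lem:cap}, in both models
\[
\P(X_i=x\mid\cF_{i-1})\le Cb^{-1}i^{1/d-1}\qquad\text{for all }x,
\]
where we put $b:=1$ for the ballistic model. The sum $W$ of these bounds over $i\le n$ is at most $Cb^{-1}n^{1/d}$.

We now count as in \cite{K87}. If $A_n$ reaches distance $t$, then some nearest-neighbor path of $k=\lceil t\rceil$ steps from the origin has been filled at increasing times. This has probability at most $(2d)^kW^k/k!\le(2d\ee W/k)^k$, which is at most $\ee^{-t}$ for $t\ge2d\ee^2W$. The almost sure upper bound follows from the Borel--Cantelli lemma, and the lower bound holds for any set of $n$ sites.
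\end{proof}

We turn to the continuum model. By the Brunn--Minkowski inequality, $K_{i-1}+B(0,r_i)$ has volume at least $\omega_d(S_{i-1}+r_i)^d\ge\omega_dS_i^d$. The center $X_i$ lies on the sampled line, so Lemma~\ref{lem:shadow} gives
\begin{equation}\label{eq:hit}
\P\big(X_i\in B(z,\rho)\mid\cF_{i-1},r_i\big)\le c_*(\rho/S_i)^{d-1}
\end{equation}
for all $i\ge2$, all $\rho>0$ and all $\cF_{i-1}$-measurable $z$.

The first proposition treats the layers $\{i:r_i>s\}$ one at a time. Define
\[
W_n(s):=\sum_{i\le n}\mathbf 1_{\{r_i>s\}}S_i^{1-d},\qquad\Psi_n(\e):=\int_0^\e W_n(s)^{1/d}\,\dd s,\qquad\Phi_n:=\Psi_n(\infty)^d,
\]
together with the truncated passage time
\[
H_n(L,\e):=\max\Big\{\sum_{i\in\gamma,\ i\ge2}(r_i\wedge\e):\gamma\in\cC_n,\ w(\gamma)\le L\Big\},
\]
where $\max\emptyset:=0$.

\begin{proposition}\label{prop:layers}
For deterministic radii and all $n$, $L$ and $\e$, there is a random variable $Z\ge0$ with $\E\,\ee^Z\le2$ such that
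\[
H_n(L,\e)\le CL^{1-1/d}\Psi_n(\e)+\e Z.
\]
\end{proposition}

Let us record a consequence. Put $N_n(s):=|\{i\le n:r_i>s\}|$. Minkowski's inequality gives $\int_0^\infty N_n(s)^{1/d}\dd s\ge S_n$. Since $W_n\ge S_n^{1-d}N_n$, it follows that $\Phi_n\ge S_n\ge r_n^*$. If $H_n>L\ge\Phi_n$, then \eqref{eq:stop} and the proposition, applied to $H_n(2L,r_n^*)$, yield
\[
L<r_1+C(2L)^{1-1/d}\Phi_n^{1/d}+r_n^*Z.
\]
For a suitable $C_0=C_0(d,\nu)$ and $L\ge C_0\Phi_n$, the first two terms add up to at most $L/2$. Therefore
\begin{equation}\label{eq:tail}
\P(H_n>L)\le2\exp\Big(-\frac L{2r_n^*}\Big)\qquad\text{for all }L\ge C_0\Phi_n.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:any}]
We have $W_n(s)\le ns^{1-d}$ for all $s$, and $W_n(s)=0$ for $s\ge S_n$. Moreover,
\[
\int_0^\infty W_n(s)s^{d-1}\dd s=\sum_{i\le n}\frac{S_i^d-S_{i-1}^d}{dS_i^{d-1}}\le S_n.
\]
We use the first bound on $[0,S_n/n]$ and H\"older's inequality on $[S_n/n,S_n]$. This gives
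\[
\Phi_n^{1/d}\le dS_n^{1/d}+S_n^{1/d}(\log n)^{1-1/d},
\]
so that $\Phi_n\le CS_n(\log n)^{d-1}$. The first claim follows from \eqref{eq:length} and \eqref{eq:tail} with $L=tS_n/2$.

For i.i.d.\ radii, condition on them. By the Borel--Cantelli lemma, almost surely $S_n\le R_n\le CS_n(\log n)^{d-1}$ for large $n$. Also $\liminf_nS_n^d/n>0$ by the law of large numbers. Hence $\log R_n/\log S_n\to1$, which is the second claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:heavy}]
If $i$ is the $j$-th index with $r_i>s$, then $S_i\ge j^{1/d}s$. Summing over $j$ gives $W_n(s)\le dN_n(s)^{1/d}s^{1-d}$. By Jensen's inequality and Karamata's theorem, for each fixed $y>0$ and all large $n$,
\begin{equation}\label{eq:kar}
\E\Psi_n(ya_n)\le C\int_0^{ya_n}\big(n\bF(s)\big)^{1/d^2}s^{1/d-1}\dd s\le Cy^{(d-\alpha)/d^2}a_n^{1/d}.
\end{equation}
Here we used that the integrand has index $(d-\alpha)/d^2-1>-1$.

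Now $\Phi_n=\Psi_n(ya_n)^d$ when $r_n^*\le ya_n$, and $\P(r_n^*\le ya_n)\to\exp(-y^{-\alpha})$. Thus $\Phi_n/a_n$ is tight. By \eqref{eq:tail}, applied conditionally on the radii, so are $H_n/a_n$ and $R_n/a_n$. The sequence $a_n/S_n\le a_n/r_n^*$ is also tight, and therefore so is $1/\varphi_n$.

From any point of $K_n$, follow the ancestors until a ball of radius greater than $\e a_n$, or the origin, is reached. On the event $\{H_n\le La_n\}$ this shows that
\[
d_{\mathrm H}(K_n,K_n^\e)\le2r_1+2H_n(La_n,\e a_n).
\]
By Proposition~\ref{prop:layers} and \eqref{eq:kar}, for large $n$ the last term has mean at most $C(L^{1-1/d}\e^{(d-\alpha)/d^2}+\e)a_n$. We conclude by Markov's inequality, letting $n\to\infty$, then $\e\to0$, then $L\to\infty$.
\end{proof}

The second proposition treats all the layers together.

\begin{proposition}\label{prop:joint}
Under Assumption (F), there is a constant $C$ such that almost surely $H_n\le Cn^{1/d}$ for all large $n$.
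\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th:compact}]
We have $S_n\le R_n\le2H_n$, and $S_n^d/n\to\E r_1^d\in(0,\infty)$ almost surely. The result follows from Proposition~\ref{prop:joint}.
\end{proof}

For the converse we run the process in continuous time. Given $M>0$ and independent standard exponential variables $\zeta_i$, let particle $n$ arrive at time
\[
T_n:=\sum_{i<n}\frac{\zeta_i}{\omega_{d-1}(R_i+M)^{d-1}}.
\]

\begin{proposition}\label{prop:depo}
Under the hypotheses of Theorem~\ref{th:sharp}, for every $V>0$ there is $M$ such that $\liminf_nR_n/T_n\ge V$ almost surely on the event $\{T_n\to\infty\}$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th:sharp}]
Fix $\Xi>0$, and consider the event that $R_n\le\Xi n^{1/d}$ for all $n$. On this event the law of large numbers gives
\[
\liminf_n\frac{T_n}{n^{1/d}}\ge\frac d{\omega_{d-1}\Xi^{d-1}},
\]
whatever the value of $M$. Hence $T_n\to\infty$ and $\limsup_nR_n/T_n\le\omega_{d-1}\Xi^d/d$. By Proposition~\ref{prop:depo} with a larger $V$, the event has probability zero.
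\end{proof}

\section{Proof of Proposition \ref{prop:layers}}\label{sec:layers}

\subsection{A Bernoulli last passage problem}

Give weight $1$ to the particles in a deterministic set $I\subseteq\{2,\dots,n\}$, and weight $0$ to the others. Let $N(I,L)$ be the largest $k$ for which there are $i_1<\dots<i_k$ in $I$ with
\[
\sum_{l=1}^k|X_{i_l}-X_{i_{l-1}}|\le L,\qquad\text{where }i_0:=1.
\]
The next lemma plays the role of the estimate for Bernoulli ballistic deposition in \cite{CDS}. For Poisson points, first moment bounds of this kind are standard; see \cite{GM}.

\begin{lemma}\label{lem:bern}
Let $\Gamma:=\big(c_*L^{d-1}\sum_{i\in I}S_i^{1-d}\big)^{1/d}$. For every integer $k\ge1$,
\[
\P\big(N(I,L)\ge k\big)\le(\ee\Gamma/k)^{dk}.
\]
\end{lemma}

\begin{proof}
For $\lambda>0$ and $\cF_{i-1}$-measurable $z$, the bound \eqref{eq:hit} gives
\[
\E\big(\ee^{-\lambda|X_i-z|}\mid\cF_{i-1}\big)\le c_*S_i^{1-d}\int_0^\infty\lambda\ee^{-\lambda\rho}\rho^{d-1}\dd\rho=c_*S_i^{1-d}(d-1)!\,\lambda^{1-d}.
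\]
For fixed $i_1<\dots<i_k$ we apply this $k$ times, starting from the last index. Markov's inequality and a sum over the indices then give
\[
\P\big(N(I,L)\ge k\big)\le\frac{\ee^{\lambda L}}{k!}\Big(\frac{(d-1)!\,\Gamma^d}{(\lambda L)^{d-1}}\Big)^k.
\]
Take $\lambda L=(d-1)k$, and use $k!\ge(k/\ee)^k$ and $(d-1)!\le(d-1)^{d-1}$.
\end{proof}

\subsection{Conclusion of the proof}

Let $I_s:=\{2\le i\le n:r_i>s\}$ and $\Gamma_s:=(c_*(2L)^{d-1}W_n(s))^{1/d}$. By \eqref{eq:length} and the triangle inequality, an ancestral line of weight at most $L$ contains at most $N(I_s,2L)$ particles of $I_s$. Since $r\wedge\e=\int_0^\e\mathbf 1_{\{r>s\}}\dd s$, we obtain
\[
H_n(L,\e)\le\int_0^\e N(I_s,2L)\,\dd s\le\ee^2\int_0^\e\Gamma_s\,\dd s+\int_0^\e Z_s\,\dd s,
\]
where $Z_s:=(N(I_s,2L)-\ee^2\Gamma_s)^+$. The first term equals $CL^{1-1/d}\Psi_n(\e)$. Lemma~\ref{lem:bern} gives $\P(Z_s>z)\le\ee^{-2z}$ for $z\ge0$, and hence $\E\,\ee^{Z_s}\le2$. By Jensen's inequality, $Z:=\e^{-1}\int_0^\e Z_s\,\dd s$ satisfies the same bound. \qed

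\section{Proof of Proposition \ref{prop:joint}}\label{sec:joint}

The previous argument lets a path spend all of its length on each layer. Here we reveal the particles of a path from the largest to the smallest, and record how much length each group adds. These increments have a bounded sum, so most of them are small. A group with a small increment lies close to the polygon already drawn, which is unlikely.

\subsection{Flat sequences}

Let $m\ge1$, $k=2^m-1$ and $z_1,\dots,z_k\in\R^{d+1}$. For $\Pi\subseteq\{1,\dots,k\}$, let $\ell(\Pi)$ be the length of the polygon which starts at $0$, visits the points $z_l$, $l\in\Pi$, in increasing order of $l$, and returns to $0$. For $\theta\in(0,1]$, we call the sequence $(m,\theta)$-\emph{flat} if there are sets $\emptyset=\Pi_0\subset\dots\subset\Pi_m=\{1,\dots,k\}$ with $|\Pi_h|=2^h-1$ such that
\[
\ell(\Pi_m)\le1\qquad\text{and}\qquad\ell(\Pi_h)-\ell(\Pi_{h-1})\le4^{m-h}\theta^2\quad(1\le h\le m).
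\]
The following deterministic lemma is proved in Section~\ref{sec:count}.

\begin{lemma}\label{lem:count}
Let $\delta:=\theta2^{-m}$, and partition $\R^{d+1}$ into the cells $y+[0,\delta)^{d+1}$, $y\in\delta\Z^{d+1}$. The $(m,\theta)$-flat sequences give rise to at most $(C(d)/\theta)^k$ different sequences of cells.
\end{lemma}

\subsection{Flat sequences of large particles are rare}

Call $i$ \emph{regular} if $S_{i-1}^d\ge\frac12i\,\E r_1^d$. This event belongs to $\cF_{i-1}$. Almost surely only finitely many indices are not regular, so the sum $G$ of their radii is finite.

Let $\tau_i$ be uniform on $((i-1)^{1/d},i^{1/d}]$, independently of everything else, and include $\tau_i$ in $\cF_i$. This interval has length at least $i^{1/d-1}/d$. Hence, for every interval $U$,
\begin{equation}\label{eq:clock}
\sum_ii^{1/d-1}\P(\tau_i\in U)\le d|U|.
\end{equation}
Fix $\Xi\ge1$, to be chosen later. No constant below depends on it. Put $L:=\Xi n^{1/d}$ and define the space-time points
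\[
P_i:=\Big(\frac{X_i}{16L},\frac{\tau_i}{4n^{1/d}}\Big)\in\R^{d+1},\qquad i\le n.
\]

\begin{lemma}\label{lem:rare}
Let $k=2^m-1$ and $s>0$. The probability that there are regular indices $i_1<\dots<i_k\le n$, all with radius greater than $s$, such that $(P_{i_1},\dots,P_{i_k})$ is $(m,\theta)$-flat, is at most $p(m,\theta,s)^k$, where
\[
p(m,\theta,s):=C_1\Xi^{d-1}n\bF(s)\,\theta^{d-1}2^{-md}
\]
and $C_1=C_1(d,\nu,F)$.
\end{lemma}

\begin{proof}
If $P_i$ lies in a given cell of side $\delta$, then $X_i$ lies in a given cube of side $16L\delta$, and $\tau_i$ lies in a given interval $U$ of length $4\delta n^{1/d}$. By \eqref{eq:hit}, the conditional probability given $\cF_{i-1}$ that this happens, with $i$ regular and $r_i>s$, is at most
\[
C\bF(s)(L\delta)^{d-1}i^{1/d-1}\P(\tau_i\in U).
\]
These bounds are deterministic, and by \eqref{eq:clock} their sum over $i$ is at most $C\Xi^{d-1}n\bF(s)\delta^d$. By successive conditioning, a given sequence of $k$ cells is visited in order by such particles with probability at most $(C\Xi^{d-1}n\bF(s)\delta^d)^k$. Now take $\delta=\theta2^{-m}$ and apply Lemma~\ref{lem:count}.
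\end{proof}

For $m\ge1$ and $\theta\in\Theta_m:=\{1,2^{-1},\dots,2^{-m}\}$, let $s(m,\theta)$ be the smallest $s\ge n^{1/d}4^{-m}$ with $p(m,\theta,s)\le1/\ee$. It exists because $\bF$ is right-continuous and tends to $0$. Let $\mathcal B_n$ be the union over $m$ and $\theta$ of the events in Lemma~\ref{lem:rare} with $s=s(m,\theta)$. Since $p^k\le p\,\ee^{1-k}$ when $p\le1/\ee$, we have
\[
\P(\mathcal B_n)\le C_1\Xi^{d-1}\sum_{m\ge1}(m+1)\,\ee^{2-2^m}\,n\bF(n^{1/d}4^{-m}).
\]
The sum of $n\bF(n^{1/d}4^{-m})$ over $n=1,2,4,\dots$ is at most $2\cdot4^{md}\E r_1^d$. Thus $\sum_j\P(\mathcal B_{2^j})<\infty$.

\subsection{Conclusion of the proof}

Almost surely, if $n$ is a large enough power of $2$, then $\mathcal B_n$ does not occur, $G\le n^{1/d}$ and $r_n^*\le n^{1/d}$. The last fact follows from $\E r_1^d<\infty$. Suppose that $H_n>L$ for such an $n$, and let $\gamma$ be given by \eqref{eq:stop}.

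Rank the regular particles of $\gamma$ by decreasing radius. For each $m\ge1$ such that there are at least $2^m-1$ of them, let $\Pi_m$ consist of the first $2^m-1$, and let $s_m$ be the smallest radius in $\Pi_m$. Put $\Pi_0:=\emptyset$. The particles with ranks from $2^m-1$ to $2^{m+1}-2$ have radius at most $s_m$. Hence
\begin{equation}\label{eq:weight}
L<w(\gamma)\le G+\sum_m2^ms_m.
\end{equation}

Let $\ell(\Pi_m)$ be the length of the closed polygon from $0$ through the points $P_i$, $i\in\Pi_m$, in order of arrival. By \eqref{eq:length}, and because the $\tau_i$ increase, $\ell(\Pi_m)\le2(\frac14+\frac14)=1$. So the increments $g_h:=\ell(\Pi_h)-\ell(\Pi_{h-1})\ge0$ have sum at most $1$. Let $\theta_m$ be the smallest element of $\Theta_m$ with $\theta_m^2\ge\max_{h\le m}4^{h-m}g_h$. Then the points of $\Pi_m$ form an $(m,\theta_m)$-flat sequence, and
\begin{equation}\label{eq:budget}
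\sum_m\theta_m^2\le\sum_m\Big(4^{-m}+4\sum_{h\le m}4^{h-m}g_h\Big)\le6.
\end{equation}
Since $\mathcal B_n$ does not occur, $s_m\le s(m,\theta_m)$.The indices $m$ with $s_m\le2n^{1/d}4^{-m}$ contribute at most $2n^{1/d}$ to \eqref{eq:weight}. For every other $m$, the minimality of $s(m,\theta_m)$ gives $p(m,\theta_m,s_m/2)>1/\ee$, that is,
\begin{equation}\label{eq:rank}
2^m\le C\,\Xi^{1-1/d}n^{1/d}\,\bF(s_m/2)^{1/d}\,\theta_m^{1-1/d}.
\end{equation}
Group these indices according to the $j\in\Z$ for which $2^j\le s_m/2<2^{j+1}$. If group $j$ is nonempty, let $m(j)$ be its largest element. The group contributes at most $2^{m(j)+1}2^{j+2}$ to \eqref{eq:weight}. By \eqref{eq:rank}, all groups together contribute at most
\[
C\,\Xi^{1-1/d}n^{1/d}\sum_j\big(2^{jd}\bF(2^j)\big)^{1/d}\theta_{m(j)}^{1-1/d}.
\]
The $m(j)$ are distinct. By \eqref{eq:J}, \eqref{eq:budget} and H\"older's inequality with exponents $\frac{2d}{d+1}$ and $\frac{2d}{d-1}$, the last sum is at most $J^{\frac{d+1}{2d}}6^{\frac{d-1}{2d}}$. Dividing \eqref{eq:weight} by $n^{1/d}$, we arrive at
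\[
\Xi<3+C\,\Xi^{1-1/d}.
\]
This is false for a sufficiently large $\Xi$. For that choice, almost surely $H_n\le\Xi n^{1/d}$ for all large powers of $2$. Since $H_n$ is nondecreasing, the proposition follows. \qed

\section{Proof of Proposition \ref{prop:depo}}\label{sec:depo}

We show that the aggregate dominates the deposition model of \cite{CDS}, in dimension $d-1$ and with every block sticky, and that this model is fast. We rely on the following consequence of \cite[Theorem~2]{BSV}, which is used nowhere else.

\begin{quote}
Put i.i.d.\ nonnegative weights on $\Z^d$ whose tail makes the integral in (F) diverge. Let $\mathcal L_N$ be the largest weight of a directed nearest-neighbor path from $0$ to $(N-1,\dots,N-1)$. Then $\E\mathcal L_N/N\to\infty$.
\end{quote}

\subsection{Step 1: coupling with ballistic deposition}

Choose coordinates so that $\nu$ gives mass $\nu_0>0$ to the downward vertical direction. Let $r_0:=2\sqrt d$. Since (F) fails, the radii are unbounded, so we may fix $M_0$ with $F((r_0,M_0])>0$. Let $M\ge M_0$.

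When the cluster is $K$ and its radius is $R$, particles arrive along the lines that lead to a collision with intensity
\[
\frac{\omega_{d-1}(R+M)^{d-1}}{\mu(K+B(0,r))}\,F(\dd r)\,\nu(\dd u)\,\dd y\,\dd t.
\]
For $r\le M$ the fraction is at least $1$. We can therefore construct the process from a Poisson process $\xi$ of vertically falling particles with radii in $(r_0,M]$ and intensity $\nu_0F(\dd r)\,\dd y\,\dd t$. Each of these is added if it hits the cluster, and further particles are added at the remaining rate.

Partition the horizontal hyperplane into unit cubes centered at the sites $x\in\Z^{d-1}$. Start with $h(0)=0$ and $h(x)=-\infty$ for $x\ne0$. When a particle of $\xi$ with radius $r$ falls with its center above cube $x$, replace $h(x)$ by
\[
r+\max_{|x'-x|\le1}h(x').
\]
We claim that, whenever $h(x)>-\infty$, the cluster contains a point of height at least $h(x)$ above cube $x$. Indeed, a point of the cluster above a cube $x'$ with $|x'-x|\le1$ is at horizontal distance less than $r_0$ from the center of the falling particle. So this center stops no lower than that point, and the top of the particle is higher by $r$. The claim follows by induction.

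It now suffices to choose $M$ so that $\liminf_t t^{-1}\max_xh(x)\ge V$ almost surely. We may restart $h$ from a maximizing site at the multiples of any fixed time $T$. By monotonicity and the law of large numbers, it is then enough to find $M$ and $T$ such that $\max_xh(x)$ has mean at least $VT$ at time $T$.

\subsection{Step 2: comparison with directed paths}

Cut time into slots of length $t_0:=8/(\nu_0F((r_0,M_0]))$, numbered from $0$. During half a slot, each cube receives at least $4$ particles on average. To $v\in\Z_{\ge0}^d$ associate the cube $x(v):=(v_1,\dots,v_{d-1})$ and the slot $v_1+\dots+v_d$. Let the weight of $v$ be the largest radius falling on this cube during the second half of this slot, or $0$ if there is none.

These weights are i.i.d. As $M\to\infty$ they increase to variables whose tail is comparable to $\bF$ on $[r_0,\infty)$. By the quoted result and monotone convergence, we can choose $N$ and then $M$ so that $\E\mathcal L_N\ge2VT$, where $T:=dNt_0$.

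Condition on the second halves of all slots, and fix a maximizing path $v^0,v^1,\dots$. The cubes $x(v^0),x(v^1),\dots$ trace a nearest-neighbor route, with at most one step per slot. Let a walker follow this route. It moves only during first halves, it steps to the next cube when a particle falls there, and in slot $k$ it does not go beyond $x(v^k)$. The value of $h$ at the walker's position never decreases. If the walker has reached $x(v^k)$ by the middle of slot $k$, then this value increases by at least the weight of $v^k$ during the second half.

The number $Q_k$ of steps by which the walker lags at the middle of slot $k$ satisfies $Q_0=0$ and $Q_k\le(Q_{k-1}+1-Y_k)^+$, where the $Y_k$ are independent Poisson variables of mean $4$. By Chernoff's bound,
\[
\P(Q_k>0)\le\sum_{j\ge1}\P(Y_1+\dots+Y_j<j)\le\sum_{j\ge1}\ee^{j-4j(1-1/\ee)}<\frac12.
\]
The path uses fewer than $dN$ slots. Hence at time $T$ we have $\E\max_xh(x)\ge\frac12\E\mathcal L_N\ge VT$. \qed

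\section{Technical Appendix}\label{sec:app}

\subsection{Proof of Lemma \ref{lem:shadow}}

The Loomis--Whitney inequality \cite{LW} states that $\prod_{j=1}^d\pi_{u_j}(E)\ge\vol(E)^{d-1}$ for an orthonormal basis $u_1,\dots,u_d$. After a linear change of variables, it gives
\[
\prod_{j=1}^d\pi_{u_j}(E)\ge|\det(u_1,\dots,u_d)|\,\vol(E)^{d-1}
\]
for arbitrary unit vectors. Integrating with respect to $\nu^{\otimes d}$, we get $\mu(E)\ge\kappa\vol(E)^{1-1/d}$, where $\kappa^d:=\int|\det|\,\dd\nu^{\otimes d}$. This constant is positive because the support of $\nu$ spans $\R^d$. The lines meeting a ball of radius $\rho$ have measure $\omega_{d-1}\rho^{d-1}$, and the lemma follows. \qed

\subsection{Proof of Lemma \ref{lem:cap}}

Let $p_u$ be the transition matrix of the $(-u)$-walk, and let $G_{u,z}:=\sum_{j\ge0}z^jp_u^j$ for $\frac12\le z\le1$. For $z<1$ and a real function $f$ of finite support,
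\begin{equation}\label{eq:fourier}
\langle f,G_{u,z}f\rangle=\int_{[-\pi,\pi]^d}|\widehat f(k)|^2\frac{a(k)}{a(k)^2+(u\cdot v(k))^2}\,\frac{\dd k}{(2\pi)^d},
\end{equation}
where $a(k):=1-\frac zd\sum_j\cos k_j>0$ and $v(k):=\frac{zb}d(\sin k_j)_{j\le d}$. Letting $z\uparrow1$, we see that the Green function $G_u:=G_{u,1}$ has a positive semidefinite symmetric part.

Extend $q_u$ by zero outside $D$. Decomposing according to the last visit to $D$ gives $G_uq_u=1$ on $D$. Since $G_u$ has nonnegative entries, the Cauchy--Schwarz inequality yields
\[
|D|=\langle\mathbf 1_D,G_uq_u\rangle\le\langle\mathbf 1_D,(G_u+G_u^{\mathsf T})q_u\rangle\le2\langle\mathbf 1_D,G_u\mathbf 1_D\rangle^{1/2}\cp_u(D)^{1/2}.
\]
So it suffices to prove that
\begin{equation}\label{eq:energy}
\int\langle\mathbf 1_D,G_u\mathbf 1_D\rangle\,\sigma(\dd u)\le Cb^{-1}|D|^{1+1/d}.
\end{equation}

For $v\ne0$ we have $\sigma(\{u:|u\cdot v|\le t|v|\})\le Ct$ for all $t>0$. Therefore
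\[
\int\frac{a\,\sigma(\dd u)}{a^2+(u\cdot v)^2}\le C\int_0^\infty\frac{a\,\dd t}{a^2+t^2|v|^2}\le\frac C{|v|}.
\]
On $[-\frac\pi2,\frac\pi2]^d$ we have $|v(k)|\ge b|k|/(\pi d)$, and elsewhere $a(k)\ge1/d$. In both cases, the average over $u$ of the fraction in \eqref{eq:fourier} is at most $C/(b|k|)$. Now use $|\widehat{\mathbf 1_D}|\le|D|$ for $|k|\le|D|^{-1/d}$, and Parseval's identity for larger $|k|$. This gives
\[
\int_{[-\pi,\pi]^d}\frac{|\widehat{\mathbf 1_D}(k)|^2}{|k|}\,\dd k\le C|D|^{1+1/d},
\]
and \eqref{eq:energy} follows by monotone convergence as $z\uparrow1$. \qed

\subsection{Proof of Lemma \ref{lem:count}}\label{sec:count}

There are at most $\prod_h2^{|\Pi_h|}\le4^k$ choices for the sets $\Pi_h$, so we fix them. Put $z_0=z_{k+1}=0$, and let $y_l\in\delta\Z^{d+1}$ be the corner which labels the cell of $z_l$. Fix $h$, and suppose that $y_l$ is known for $l\in\Pi_{h-1}$. We count the possible values of $y_l$ for the $q:=2^{h-1}$ new indices $l\in\Pi_h\setminus\Pi_{h-1}$.

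The consecutive elements $l'<l''$ of $\Pi_{h-1}\cup\{0,k+1\}$ define $q$ gaps. To each gap we attach the unit vector $v$ in the direction of $y_{l''}-y_{l'}$, or a fixed unit vector if this difference vanishes. These vectors are known. For a new index $l$, let $\Delta_l:=y_l-y_{l^-}$, where $l^-$ is the predecessor of $l$ in $\Pi_h\cup\{0\}$. Let $\Delta_l^\perp$ be the component of $\Delta_l$ orthogonal to the vector $v$ of its gap. The $\Delta_l$ determine the new corners. We claim that
\begin{equation}\label{eq:claim}
\sum_l|\Delta_l|\le C\qquad\text{and}\qquad\sum_l|\Delta_l^\perp|\le C2^{m-h}\theta.
\end{equation}

Replacing the corners $y_l$ by the points $z_l$ changes each sum by at most $Cq\delta\le C\theta$. The first bound is then clear. For the second, consider the part of the polygon $\Pi_h$ which spans one gap. Let $\lambda$ be its length, and let $g:=\lambda-|z_{l''}-z_{l'}|$ be its excess. We show that the components of its sides orthogonal to $v$ have total length at most $\sqrt{2\lambda g}+C\delta$.

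If $g\ge\lambda/2$, this holds because $\lambda\le\sqrt{2\lambda g}$. Otherwise $|z_{l''}-z_{l'}|>\lambda/2$, so the direction $v'$ of $z_{l''}-z_{l'}$ satisfies $|v-v'|\le C\delta/\lambda$. Each side $x$ satisfies
\[
|x-(x\cdot v')v'|^2\le2|x|\,(|x|-x\cdot v'),
\]
and the quantities $|x|-x\cdot v'$ add up to $g$. By the Cauchy--Schwarz inequality, the components orthogonal to $v'$ have total length at most $\sqrt{2\lambda g}$. Passing from $v'$ to $v$ adds at most $\lambda|v-v'|\le C\delta$.

Over all gaps, the lengths $\lambda$ add up to at most $1$ and the excesses $g$ to at most $4^{m-h}\theta^2$. Another application of the Cauchy--Schwarz inequality proves \eqref{eq:claim}.

Put $t_1:=1/q$ and $t_2:=2^{m-h}\theta/q$. Both are at least $\delta$. Comparing the sum with an integral, we get, uniformly in the unit vector $v$,
\[
\sum_{x\in\delta\Z^{d+1}}\exp\Big(-\frac{|x\cdot v|}{t_1}-\frac{|x-(x\cdot v)v|}{t_2}\Big)\le C\,\frac{t_1t_2^d}{\delta^{d+1}}\le\frac C\theta\,2^{(2d+1)(m-h)}.
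\]
By \eqref{eq:claim}, for every possible family $(\Delta_l)$ the product of the $q$ corresponding exponentials is at least $\ee^{-Cq}$. Hence there are at most $(C\theta^{-1}2^{(2d+1)(m-h)})^q$ such families. Finally we multiply over $h$. Since $\sum_h2^{h-1}=k$ and $\sum_h2^{h-1}(m-h)\le2k$, the product is at most $(C/\theta)^k$. \qed

\end{document}
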